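\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\sx}{\mathsf{x}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\sZ}{\mathsf{Z}}
\newcommand{\sS}{\mathsf{S}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Separation for the three-dimensional Prandtl equations]{The unsteady separation for the three-dimensional Prandtl equations}
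\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove finite time separation for the three-dimensional viscous Prandtl equations on a flat plate, with no symmetry assumption. It occurs for all large multiples of each datum in an open and dense set of Gevrey data. The tangential particle positions stay smooth up to the separation time, and the singularity has the structure predicted by van Dommelen and Cowley in 1990.
\end{abstract}
\maketitle

\section{Introduction}

We study the unsteady Prandtl equations on a flat plate in three space dimensions,
\begin{equation}\label{P}
\begin{cases}
\partial_tu+u\cdot\nabla_xu+w\,\partial_yu=\nu\,\partial_y^2u,\qquad \nabla_x\cdot u+\partial_yw=0,\\
(u,w)|_{y=0}=0,\qquad \lim_{y\to\infty}u=U,\qquad u|_{t=0}=u_0,
\end{cases}
\end{equation}
where $(x,y)\in\Omega=\T^2\times(0,\infty)$. Here $u\in\R^2$ is the tangential velocity, $w$ is the normal velocity, and the outer flow $U\in\R^2$ is constant. Both $\nu^{-1}u(t/\nu,x,y)$ and $u(t,x,\sqrt\nu\,y)$ solve the equations with unit viscosity. Taking $\nu$ small therefore means taking a large multiple of the datum, or a thick layer.

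The system also has a Lagrangian form. Label the particles by their initial positions $a=(\xi,\eta)\in\Omega$, and let $X(t,a)$ and $V(t,a)$ be their tangential position and velocity. By incompressibility $\partial_y$ becomes the vector field
\[
Y=b\cdot\nabla,\qquad b=\nabla X^1\times\nabla X^2,\qquad \nabla=\nabla_a,
\]
and one obtains the closed system
\begin{equation}\label{L}
\partial_tX=V,\qquad \partial_tV=\nu Y^2V,\qquad V|_{\eta=0}=0,\qquad (X,V)|_{t=0}=(\xi,u_0).
\end{equation}
The height $H$ of a particle is recovered afterwards from $YH=1$, $H|_{\eta=0}=0$. It becomes infinite when $b$ acquires a zero.

Van Dommelen and Shen \cite{VS} found numerically that two-dimensional boundary layers break down in this way. Van Dommelen and Cowley \cite{VC} treated three-dimensional flows. They \emph{assumed} that $X$ stays smooth until $b$ first vanishes. From this they deduced that the fluid erupts in a curved ridge of width $(T-t)^{3/2}$, length $(T-t)^{1/2}$ and height $(T-t)^{-1/4}$. Our purpose is to prove that viscous solutions behave in this way. We first recall the rigorous results.

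The Prandtl equations are locally well-posed for analytic data \cite{SC} and for Gevrey data, in two dimensions \cite{DG} and in three \cite{LMY}. Small three-dimensional solutions exist for a long time \cite{PX}. The linearized equations can be ill-posed in Sobolev spaces \cite{GD,LWY}, so one cannot expect to close an estimate with finitely many derivatives.

E and Engquist \cite{EE} and Kukavica, Vicol and Wang \cite{KVW} proved blow-up for two-dimensional solutions which are odd in $x$, using a closed equation on the symmetry axis. Collot, Ghoul, Ibrahim and Masmoudi \cite{CGIM} found a stable profile for that equation and solved the full system in a shrinking neighborhood of the axis. These results need the symmetry, and they do not exclude an earlier singularity away from the axis.

The work closest to ours is that of Collot, Ghoul and Masmoudi \cite{CGM}; see also \cite{HH}. They proved that the van Dommelen--Shen singularity is the generic one away from the wall for the \emph{inviscid two-dimensional} equations. In that case $X$ solves an ordinary differential equation and is automatically smooth. We know of no earlier construction of the three-dimensional singularity of \cite{VC} with viscosity.

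Our starting point is the proof of wave breaking for Whitham-type equations by Saut and Wang \cite{SW}. They follow the particle paths and find a quantity $q(t)$ which vanishes linearly at the breaking time. Higher derivatives are estimated in $L^2$, where the perturbing operator is skew-symmetric. These norms may blow up, but only like explicit and nearly sharp powers of $q$. Interpolation then gives back the pointwise bounds needed along the paths.

We use the same scheme with $\min|b|$ in the role of $q$ and with $Y$ as the skew-symmetric operator. Because of the loss of derivatives it must be run at all orders $k$ at once. The obstacle is that commuting $k$ derivatives with $\nu Y^2$ produces a growth rate $\nu k^2$, which no Gevrey norm tolerates. Our new ingredient is to measure $\nabla^kV$ in a Riemannian metric built from the forms $dX^1,dX^2$, which are invariant under $Y$. The main part of the commutator is then controlled by the dissipation of order $k-1$. This metric degenerates at separation, and we regularize it during the last $1/k$ units of time, when the rate $\nu k^2$ is harmless. As in \cite{SW}, the argument closes because the rate of degeneration is known with an almost sharp constant.

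Several auxiliary devices are borrowed. Singular top order energies above a smooth geometric solution are familiar from \cite{Chr}, and frequency dependent regularization of a degenerate energy from \cite{CJS}. Near the wall we use conormal derivatives as in \cite{MR}. The approximation by a time delay is Tonelli's, and the uniqueness proof is of Yudovich type. The passage from a smooth $X$ to the profile follows \cite{VC,CGM}.

\section{The main results}

We write $\|\cdot\|$ for the norm of $L^2(\Omega)$. Fix $U\in\R^2$ and $\varrho>0$. Let $\mathcal G$ be the affine Banach space of maps $u_0:\overline\Omega\to\R^2$ which vanish on the wall and satisfy
\[
\sup_\alpha\ \varrho^{|\alpha|}\,|\alpha|!^{-3/2}\,\|\partial^\alpha(u_0-U)\|<\infty .
\]

For $\nu=0$ the solution of \eqref{L} is $X_0=\xi+tu_0(a)$. Its field $b_0$ vanishes exactly where $\nabla X_0$ has rank less than two. We therefore put
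\[
\Phi(t,n,a)=\nabla(n\cdot X_0)(t,a),\qquad
\cS=\{\Phi=0\}\subset(0,\infty)\times\mathbb S^1\times\Omega,\qquad T_0=\inf_{\cS}t .
\]
We call $u_0$ \emph{non-degenerate} if the following conditions hold.
\begin{itemize}
\item[(N1)] $T_0<\infty$, and $\cS\cap\{t=T_0\}$ is a single pair $(T_0,\pm n_0,a_0)$.
\item[(N2)] At $(T_0,n_0,a_0)$ the differential $D\Phi$ is onto, so that $\cS$ is a surface there, and the minimum of $t|_{\cS}$ is non-degenerate.
\item[(N3)] At this point the kernel of $\nabla X_0$ is a plane, on which the quadratic form $\nabla^2(n_0\cdot X_0)$ is not identically zero.
\end{itemize}

Let $\phi(\eta)$ be smooth and nondecreasing, equal to $\eta$ on $[0,1]$ and constant on $[2,\infty)$. The conormal derivatives are $Z=(\partial_{\xi_1},\partial_{\xi_2},\phi\partial_\eta)$. A solution of \eqref{L} which is smooth in $[0,t_1]\times\Omega$ is called \emph{regular} if $\nabla V$ and $Z\nabla V$ are bounded and, for some $C$,
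\[
\|\phi^{\alpha_3}\partial^\alpha(V-U)(t)\|\le C^{1+|\alpha|}|\alpha|!^{3/2}\qquad\text{for all }\alpha\text{ and all }t\le t_1 .
\]

The first theorem establishes the smoothness assumed in \cite{VC}.

\begin{theorem}[Lagrangian regularity]\label{th:main}
Let $u_0\in\mathcal G$ be non-degenerate. There are $\nu_0,C>0$, locally uniform in $u_0$, such that for every $\nu\in(0,\nu_0]$ there is a time $T$ with $|T-T_0|\le C\nu$ and with the following properties.
\begin{itemize}
\item[(i)] The system \eqref{L} has a unique solution which is regular on $[0,t_1]$ for all $t_1<T$. For $k=|\alpha|\ge1$ and $t<T$,
\begin{equation}\label{main}
\|V-u_0\|\le C\nu,\qquad
\|\phi^{\alpha_3}\partial^\alpha(V-u_0)\|\le \nu\, C^{k}k!^{3/2}\Big(T-t+\frac1k\Big)^{-3k/2}.
\end{equation}
In particular $X$ and $V$ extend smoothly to $[0,T]\times\Omega$.
\item[(ii)] One has $|b|\ge(T-t)/C$, and $b(T,\cdot)$ vanishes at exactly one point $a_*\in\Omega$.
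\item[(iii)] This solution defines a classical solution of \eqref{P} on $[0,T)$, and $|u|+|\partial_yu|\le C$.
\end{itemize}
\end{theorem}

To describe the singularity, for $\cX\in\R^2$ let $P_0(\cX)$ be the real root of
\[
Q_{\cX}(P)=P^3+(1+\cX_2^2)P+\cX_1 .
\]
Define $\cH(\cX)$, and $\Theta(\cX,\cY)$ for $0<\cY<\cH(\cX)$, by
\[
\cH=\int_{P_0}^\infty\frac{dP}{\sqrt{Q_{\cX}(P)}},\qquad
\Big|\cY-\frac{\cH}2\Big|=\frac12\int_{P_0}^{\Theta}\frac{dP}{\sqrt{Q_{\cX}(P)}} .
\]
Thus $\Theta(\cX,\cdot)$ is a Weierstrass elliptic function with real period $\cH(\cX)$.

\begin{theorem}[Separation]\label{th:profile}
In the setting of Theorem \ref{th:main} put $\tau=T-t$, $x_*=X(T,a_*)$ and $u_*=V(T,a_*)$. There are a unit vector $n_*$, numbers $\ell_1,\ell_2,\ell_3>0$, vectors $\mathsf e,\mathsf e'\in\R^2$ with $n_*\cdot\mathsf e=1$, and a smooth function $\Gamma$ with $\Gamma(T,0)=0$, for which the following holds. At the point
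\[
x=x_*-\tau u_*+\ell_2\tau^{1/2}\cX_2\,n_*^\perp+\big[\Gamma(t,\ell_2\tau^{1/2}\cX_2)+\ell_1\tau^{3/2}\cX_1\big]n_*,
\qquad y=\ell_3\tau^{-1/4}\cY,
\]
one has, locally uniformly in $\{0<\cY<\cH(\cX)\}$,
\begin{equation}\label{profile}
\tau^{-1/2}\big(u(t,x,y)-u_*\big)\longrightarrow \ell_1\Theta(\cX,\cY)\,\mathsf e+\cX_2\,\mathsf e'\qquad\text{as }t\to T .
\end{equation}
The layer separates and the tangential gradient blows up:
\begin{equation}\label{break}
\lim_{t\to T}\tau^{1/4}H(t,a_*)=\tfrac12\ell_3\cH(0),\qquad
\limsup_{t\to T}\ \tau\inf_\Omega\,(n_*\cdot\nabla_x)(n_*\cdot u)\le-1 .
\end{equation}
\end{theorem}

The last theorem shows that this behavior is the typical one.

\begin{theorem}[Genericity]\label{th:generic}
The non-degenerate data form an open and dense subset of $\mathcal G$.
\end{theorem}

\begin{remark}
Since $\nu_0$ is locally uniform, rescaling gives a nonempty open set of Gevrey data for which the equations with $\nu=1$ develop this singularity. In particular the singularity is stable.
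\end{remark}

\begin{remark}
In Theorem \ref{th:generic} the density holds in the whole space $\mathcal G$, and not only among data with $T_0<\infty$. This is an effect of the cross flow. In two dimensions, monotone layers without adverse pressure gradient exist globally; see \cite{XZ} and also \cite{JLY}. In three dimensions every shear profile in $\mathcal G$ has arbitrarily small perturbations which separate when $\nu$ is small enough. The threshold $\nu_0$ depends on the perturbation.
\end{remark}

\section{Proof of Theorem \ref{th:main}}\label{sec3}

Fix $J=50$ and $M=8J+30$, and let $\delta,\eta_0$ be given by Lemma \ref{le:geo} of the Appendix. We call $X=X_0+z$ \emph{admissible} on $[0,T]$, where $T\le2T_0$, if $z\in C^1([0,T];C^\infty(\Omega))$ vanishes at $t=0$ and on the wall, every $Z^\alpha\nabla\partial_tz$ is bounded, and
\begin{equation}\label{adm}
|Z^\alpha\nabla\partial_tz|\le\delta\quad\text{for }|\alpha|\le M,\qquad b\neq0\quad\text{for }t<T .
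\end{equation}
We write $\tau=T-t$ and $S=\{\eta\le\eta_0\}$. Let $\chi(\eta)\in[0,1]$ be of Gevrey class $5/4$, equal to $1$ on $S$ and to $0$ for $\eta\ge2\eta_0$.

By Lemma \ref{le:geo}, $b^3\ge\frac12$ for $\eta\le2\eta_0$. The field $b$ is divergence free and $b^3=1$ on the wall, so
\begin{equation}\label{b3}
\partial_\eta b^3=-\partial_{\xi_1}b^1-\partial_{\xi_2}b^2,\qquad |Z^\alpha b^3|\le C\phi\quad\text{for }1\le|\alpha|\le2 .
\end{equation}
For locally Lipschitz $f=O(\eta)$, the identity $\int Y(\chi f^2/\eta)=0$ gives the Hardy inequality
\begin{equation}\label{Hardy}
\|f/\phi\|\le C(\|Yf\|+\|f\|).
\end{equation}

Given an admissible $X$, Lemma \ref{le:lin} provides the solution $V=u_0+v$ of the linear problem
\begin{equation}\label{lin}
\partial_tV=\nu Y^2V,\qquad V|_{\eta=0}=0,\qquad V|_{t=0}=u_0 .
\end{equation}
We set $v=0$ for $t\le0$. Everything rests on the following estimate.

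\begin{proposition}\label{pr:key}
There are $\nu_0,C>0$ with the following property. If $\nu\le\nu_0$, if $X$ is admissible on $[0,T]$, and if $\partial_tz(t)=v(t-h)$ for some $h>0$, then \eqref{main} holds on $[0,T)$.
\end{proposition}

We first deduce the theorem from it.

\subsection*{Existence}
Fix a small $h>0$ and take $z=0$ on $[0,h]$. Suppose that $X$ is admissible on $[0,mh]$, that $\partial_tz(t)=v(t-h)$, and that $b(mh,\cdot)$ has no zero. Proposition \ref{pr:key}, together with Lemmas \ref{le:int} and \ref{le:lin}, gives
\[
|Z^\alpha\nabla v|\le C_\alpha\nu^{1/16}\quad\text{on }[0,mh],
\]
with constants independent of $m$ and $h$. For small $\nu$ this is at most $\delta$ when $|\alpha|\le M$. So the formula $\partial_tz(t)=v(t-h)$ extends $X$ admissibly up to $(m+1)h$, or up to the first zero of $b$.

By Lemma \ref{le:geo} the process stops at a time $T_h\le T_0+C\delta$. At that time $b$ has a zero near $a_0$, and before it $|b|\ge c(T_h-t)$. The bounds \eqref{main} and \eqref{H2} are uniform in $h$. Along a subsequence $h\to0$ we thus have $T_h\to T$, and $(X,V)$ converges locally with all its space derivatives. The limit is admissible, solves \eqref{L}, and satisfies \eqref{main} and $|b|\ge c\tau$. It is regular before $T$. The right side of \eqref{main} stays bounded as $t\to T$, so by the equation the limit is smooth on $[0,T]\times\Omega$. Since the fields $b$ are uniformly Lipschitz near $a_0$, the limit $b(T,\cdot)$ has a zero.

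By the proof of Lemma \ref{le:geo}, the zeros of $b(T,\cdot)$ correspond to those of a function $\mu(T,\cdot)\ge0$. This function is $O(\nu)$-close in $C^2$ to the one associated with $X_0$, so it is strictly convex by (N2). Hence the zero is unique, and \eqref{mu} gives $|T-T_0|\le C\nu$. All constants are locally uniform in $u_0$, because in Lemma \ref{le:geo} a small change of $X_0$ can be counted as part of $z$.

\subsection*{Uniqueness}
Let $(X',V')$ be another regular solution on $[0,t_1]$. In this paragraph only, $z=X-X'$ and $v=V-V'$. Then
\[
\partial_tv=\nu Y\big(Yv+(b-b')\cdot\nabla V'\big)+\nu(b-b')\cdot\nabla(Y'V'),\qquad
\partial_t(Yz)=Yv+\partial_tb\cdot\nabla z .
\]
We have $|b-b'|\le C|\nabla z|$ and $|\nabla(Y'V')|\le C/\phi$. Hence \eqref{Hardy} gives
\[
\tfrac d{dt}\|v\|^2+\nu\|Yv\|^2\le C(\|v\|^2+\|\nabla z\|^2).
\]
Near the wall $\partial_\eta$ is a combination of $Y$ and $\partial_\xi$. Split the Fourier transforms of $\partial_\xi z$ and $\partial_\eta((1-\chi)z)$ at frequency $L^{3/2}$, where $L\ge1$. The Gevrey bounds yield
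\[
\|\nabla z\|\le C\big(\|Yz\|+L^{3/2}\|z\|+e^{-cL}\big).
\]
So $\mathcal E=\|v\|^2+\|Yz\|^2+L^2\|z\|^2$ satisfies $\mathcal E'\le CL\mathcal E+Ce^{-2cL}$ and $\mathcal E(0)=0$. Letting $L\to\infty$, we find $v=0$ on a time interval of fixed length. Iteration gives $v=0$ on $[0,t_1]$.

\subsection*{The Eulerian solution}
Lift $\xi$ to $\R^2$ and let $t_1<T$. For $\eta\le2\eta_0$ and for $\eta\ge\eta_1$ we have $|\nabla_\xi X-I|\le\frac14$, so there each fiber $\{X(t,\cdot)=x\}$ is a graph over $\eta$. On $[0,t_1]\times\R^2\times[\eta_0,\eta_1]$ the map $(t,a)\mapsto(t,X)$ is a proper submersion, also on the faces $\eta=\eta_0,\eta_1$. By Ehresmann's theorem its fibers are intervals, as they are at $t=0$.

Each fiber of $X(t,\cdot)$ is therefore a single orbit of $b$, running from $(x,0)$ to infinity. Let $H$ be the orbit time measured from the wall. Then $a\mapsto(X,H)$ is a bijection of $\overline\Omega$ with Jacobian $YH=1$. Near the wall $H=\int_0^\eta d\eta'/b^3$ along the fiber. Thus $H$ is $C^1$ in time with values in $C^\infty(\Omega)$, and $\partial_tH=O(\eta)$.

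Define $(u,w)(t,X,H)=(V,\partial_tH)$. This field is divergence free because its flow preserves volume, and $\partial_y$ corresponds to $Y$. So \eqref{P} holds, and $u$ and $\partial_yu=YV$ are bounded. This proves the theorem.

\medskip
The rest of the section proves Proposition \ref{pr:key}. We shall choose a large $R$, then a large $\Lambda$, and finally $\nu_0$. Constants $c,C$ are independent of $R,\Lambda,\nu,h,T$ and of the order of differentiation. Constants $C_R$ may depend on $R$.

\subsection*{The weights}
Let $G_\circ$ and $G$ be the metrics of Lemma \ref{le:geo}, and let $g_\circ=G_\circ^{-1}$. For $k\ge1$ set
\[
\sigma_k=\tau+\frac1k,\quad \gamma_k=\frac k{\sigma_k},\quad \epsilon_k^2=\sigma_k^2-\tau^2,\quad
G_k=G+\epsilon_k^2G_\circ,\quad g_k=R^{-2}e^{-2Kt}\sigma_k^3\,G_k^{-1},
\]
and put $\gamma_0=1$. Note that $ck\le\gamma_k\le k^2$ and $\sigma_k^{-1}\le\gamma_k^{1/2}$. We claim that
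\begin{gather}
cR^{-2}\sigma_k^3g_\circ\le g_k\le R^{-2}\sigma_kg_\circ,\qquad g_k\le CR^{-2}\sigma_k^3g_\circ\ \text{ on }S,\label{W1}\\
g_{k+1}\le g_k\le(1+1/k)^3g_{k+1},\qquad \partial_tg_k\le-\frac1{4\sigma_k}\,g_k .\label{W2}
\end{gather}
The bounds \eqref{W1} follow from \eqref{G1}. Next, $\sigma_k^{-3}G_k=\sigma_k^{-1}G_\circ+\sigma_k^{-3}(G-\tau^2G_\circ)$ increases with $k$, while $G_k$ decreases. This gives the first part of \eqref{W2}.

For the second part, take a tangent vector with $|\zeta|_{G_\circ}=1$ and write $|\zeta|_G=\tau+s$ with $s\ge0$. Then $|\zeta|_{G_k}^2\ge\sigma_k^2+s^2\ge\frac45\sigma_k(\sigma_k+s)$. By \eqref{G2},
\[
-\tfrac12\partial_t|\zeta|^2_{G_k}\le\tfrac{11}{10}(\sigma_k+s)+K|\zeta|_{G_k}^2\le\Big(\frac{11}{8\sigma_k}+K\Big)|\zeta|_{G_k}^2 .
\]
Since $\frac{11}4-3=-\frac14$, the claim follows.

We regard the array $\nabla^kf$ of partial derivatives as a symmetric covariant tensor. For a $k$-tensor $A$ let $|A|_k=k!^{-3/2}|A|_{g_k}$, with scalar product $\langle\cdot,\cdot\rangle_k$, and let $\|A\|_k$ be the $L^2$ norm of $|A|_k$. For functions put $|f|_0=|f|$, $|f|_k=|\nabla^kf|_k$, $\|f\|_k=\|\nabla^kf\|_k$ and
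\[
[f]_k=|f|_k+\mathbf 1_S\,R^{-1}\gamma_k^{-3/2}|\partial_\eta f|_{k-1}\qquad(k\ge1).
\]
Vector valued functions, such as $v$, $b$ or $\nabla f$, are treated componentwise. For $f$ independent of time and $k\ge1$, \eqref{W2} gives
\begin{equation}\label{damp}
\partial_t|f|_k\le-\tfrac18\gamma_k|f|_k,\qquad \partial_t[f]_k\le-\tfrac18\gamma_k[f]_k .
\end{equation}
For the second inequality we used $\partial_t\log\gamma_k=\sigma_k^{-1}$ and, for $k\ge2$, $\gamma_k-\gamma_{k-1}\le2\sigma_k^{-1}$.

Let $\odot$ denote the symmetrized tensor product. Symmetrization is an orthogonal projection, so \eqref{W1} and \eqref{W2} imply
\begin{gather}
|\partial_\xi f|_k+\phi|\partial_\eta f|_k\le CR\gamma_{k+1}^{3/2}|f|_{k+1},\qquad |\nabla f|_k\le CR\gamma_{k+1}^{3/2}[f]_{k+1},\label{shift}\\
\tbinom kj\big|\nabla^jf\odot\nabla^{k-j}f'\big|_k\le\tbinom kj^{-1/2}|f|_j\,|f'|_{k-j}.\label{prod}
\end{gather}
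We call a factor $\nabla^jf$ \emph{tame} if $|\nabla^jf|_{g_\circ}\le C^{j+1}j!^{3/2}$. For a tame factor, \eqref{W1} allows us to replace $|f|_j$ in \eqref{prod} by $C(C\sigma_k^{1/2}/R)^j$. This is at most $C2^{-j}$ when $R$ is large.

We also need two embeddings, valid for $k\ge1$:
\begin{equation}\label{emb}
\sup_\Omega|f|_k\le C_Rk^9\sum_{i=0}^2\big(\|f\|_{k+i}+\|\partial_\eta f\|_{k+i}\big),\qquad
\sup_\Omega\phi|f|_k\le C_Rk^{12}\sum_{i=0}^3\|f\|_{k+i}.
\end{equation}
To prove them, fix a constant vector $\zeta$. By \eqref{Gdef}, both $|\partial_\xi|\zeta|_{G_k}|$ and $\partial_\eta|\zeta|_{G_k}$ are at most $C|\zeta|_{G_\circ}\le Ck|\zeta|_{G_k}$. Here we use that the singular term $\eta^{-2}d\eta^2$ decreases with $\eta$. Hence $g_k(a)\le e^{C/k}g_k(a')$ for all $a'$ in a cube of side $k^{-2}$ with lower corner $a$. On this cube the value of a Hilbert space valued function at $a$ is bounded by $Ck^3$ times the $L^2$ norms of its derivatives $\partial^\alpha$, $\alpha\in\{0,1\}^3$. Apply this to $\nabla^kf$ with the metric frozen at $a$, and use \eqref{shift} and $\phi(a)\le\phi(a')$.

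\subsection*{The commutator}
For a vector $\zeta$ let $A_\zeta=A(\zeta,\cdot,\dots,\cdot)$, and let $A_l=A_{\partial_l}$. The Lie derivative of a symmetric $k$-tensor along $b$ is $\Lie A=YA+k\,\nabla b^l\odot A_l$. The next lemma replaces the expected factor $k$ by $\gamma_k^{1/2}$.

\begin{lemma}\label{le:comm}
Let $k\ge1$ and $A=\nabla^kv$, and let $B$ be a symmetric $k$-tensor. Then
\begin{gather}
|\Lie A-YA|_k\le Ck[v]_k,\label{crude}\\
\big|Y\langle A,B\rangle_k-\langle\Lie A,B\rangle_k-\langle A,\Lie B\rangle_k\big|\le\mathcal C_k\,|B|_k,\label{comm}
\end{gather}
where $\mathcal C_k=C\gamma_k^{1/2}[v]_k+CR^{-1}(k\sigma_k)^{-1/2}|Y\nabla^{k-1}v|_{k-1}$.
\end{lemma}

\begin{proof}
On $S$, \eqref{crude} follows from \eqref{W1} and \eqref{shift}. Off $S$, differentiating $dX(b)=0$ gives $dX(\partial_\zeta b)=-\nabla^2X(\zeta,b)$. Also $|\beta|\le C|b|$ there, with $\beta$ as in \eqref{Gdef}. Therefore
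\[
|\partial_\zeta b|_{G_k}\le C(|b|+\epsilon_k)|\zeta|_{G_\circ}\le C|\zeta|_{G_k}
\]
by \eqref{G1}, which proves \eqref{crude}.

The expression in \eqref{comm} equals $k\,k!^{-3}(\Lie g_k)^{il}\langle A_i,B_l\rangle_{g_k}$. Put $\vartheta=\Lie\beta/\beta(b)$. Since $\Lie\,dX=0$ and $dX(b)=0$, we have $\Lie G=2\,Gb\odot\vartheta$. Hence
\[
\Lie G_k=2\,G_kb\odot\vartheta+\epsilon_k^2E,\qquad E=\Lie G_\circ-2\,G_\circ b\odot\vartheta .
\]
Off $S$ we have $|\Lie\beta|\le C|b|$ and $\beta(b)\ge c|b|^2$. On $S$ one computes
\[
\vartheta=d\log(b^3/\eta),\qquad E=2\sum_{i=1,2}d\xi_i\odot(db^i-b^i\vartheta).
\]
In both regions $|\vartheta|_{g_\circ}\le C/|b|$ and $|E|_{g_\circ}\le C$. As $\epsilon_k^2\le2\sigma_k/k$ and $G_k\ge\sigma_k^2G_\circ$, it follows that
\[
\Lie g_k=-2\,b\odot\mathsf c+E',\qquad \mathsf c=g_k\vartheta,\qquad \pm E'\le C(k\sigma_k)^{-1}g_k .
\]
The term $E'$ contributes at most $C\sigma_k^{-1}|A|_k|B|_k$, which is acceptable.

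Let $|\cdot|_*$ be the norm on vectors dual to $g_k$, and let $b^\flat=g_k^{-1}b$. Every symmetric $(k-1)$-tensor $D$ satisfies
\[
|b^\flat\odot D|_{g_k}^2=\tfrac1k|b|_*^2|D|_{g_k}^2+\tfrac{k-1}k|D_b|_{g_k}^2 .
\]
We use this with $D=A_{\mathsf c}$, noting that $\langle A_{\mathsf c},B_b\rangle_{g_k}=\langle b^\flat\odot A_{\mathsf c},B\rangle_{g_k}$ and $(A_{\mathsf c})_b=(A_b)_{\mathsf c}$. The contribution of $2\,b\odot\mathsf c$ is then at most $(2I_1+I_2)|B|_k$, where
\[
I_1=k\,k!^{-3/2}|\vartheta|_{g_k}|A_b|_{g_k},\qquad I_2=k^{1/2}k!^{-3/2}|b|_*|A_{\mathsf c}|_{g_k}.
\]

Off $S$ we have $|b|_{G_k}\le C|b|(|b|+\epsilon_k)$ and $G_k\ge c(|b|+\epsilon_k)^2G_\circ$. Thus $|b|_*|\vartheta|_{g_k}\le C$, so that $I_2\le Ck^{1/2}|v|_k$ and $I_1\le Ck|v|_k$. The latter bound suffices where $|b|\le1/k$, since there $\tau\le C/k$ and hence $k\le C\gamma_k^{1/2}$.

At all remaining points, including those of $S$, we have $|b|\ge c\sigma_k$. By \eqref{W1}, $|\vartheta|_{g_k}\le CR^{-1}\sigma_k^{-1/2}$. Since $A_b=Y\nabla^{k-1}v$, the term $I_1$ is bounded by the second term of $\mathcal C_k$.

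It remains to bound $I_2$ on $S$. The vector $\mathsf c'=G_k^{-1}\vartheta$ has $|\mathsf c'|_{G_\circ}\le C$, so its normal component is $O(\eta)$. The tangential components of $\vartheta$ are $O(\eta)$ by \eqref{b3}, and the mixed entries of $G_k$ are bounded. The tangential rows of $G_k\mathsf c'=\vartheta$ then show that all components of $\mathsf c'$ are $O(\eta)$. So $|\mathsf c|\le CR^{-2}\sigma_k^3\eta$, while $|b|_*\le CR\sigma_k^{-3/2}/\eta$. We conclude that
\[
I_2\le Ck^{1/2}R^{-1}\gamma_k^{-3/2}|\nabla v|_{k-1}\le Ck^{1/2}[v]_k .\qedhere
\]
\end{proof}

\subsection*{The remainders}
Put $\tilde b=b-b_0$, $\omega_0=b_0\cdot\nabla u_0$, $F=b_0\cdot\nabla\omega_0$ and $\varpi=YV-\omega_0$. Then
\[
\varpi=Yv+\tilde b\cdot\nabla u_0,\qquad \nu^{-1}\partial_tv=Y\varpi+\tilde b\cdot\nabla\omega_0+F,
\]
and $\sum_k\|F\|_k^2\le C$ for large $R$. Differentiating $k$ times gives
\begin{equation}\label{sys}
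\nabla^k\varpi=\Lie\nabla^kv+r_k,\qquad \nu^{-1}\partial_t\nabla^kv=\Lie\nabla^k\varpi+r_k'+r_k''+\nabla^kF,
\end{equation}
where
\begin{align*}
r_k&=\sum_{j=2}^k\tbinom kj\nabla^jb^l\odot\nabla^{k-j}\partial_lv+\nabla^k(\tilde b\cdot\nabla u_0),\qquad
r_k'=\tbinom k2\nabla^2b^l\odot\nabla^{k-2}\partial_l\varpi,\\
r_k''&=\sum_{j=3}^k\tbinom kj\nabla^jb^l\odot\nabla^{k-j}\partial_l\varpi+\nabla^k(\tilde b\cdot\nabla\omega_0).
\end{align*}
Let $d_k=((k+1)\sigma_{k+1})^{-1/2}\|Y\nabla^kv\|_k$. For a finite $N$ define
\begin{gather*}
\sE^2=\sum_{k=0}^N\gamma_k\|v\|_k^2,\quad \sP^2=\sum_{k=0}^N\|\varpi\|_k^2,\quad \sD^2=\sum_{k=0}^Nd_k^2,\quad \sG^2=\sum_{k=1}^N\gamma_k\|[v]_k\|^2,\\
\sZ^2=R^2\sum_{k\ge1}\gamma_k^3\|[z]_k\|^2,\qquad \sZ_\infty=\sup_{k\ge1}\|[z]_k\| .
\end{gather*}
The first four quantities are finite by Lemma \ref{le:lin}. For now we assume
\begin{equation}\label{small}
\sZ_\infty\le c_R,
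\end{equation}
where $c_R>0$ is a small constant depending on $R$. By \eqref{shift} and \eqref{emb}, for $1\le j\le k$,
\begin{equation}\label{mid}
\|\nabla f\|_j\le C_Rk^3\|[f]_{j+1}\|,\qquad \sup_\Omega|\partial_\xi f|_j\le C_Rk^{15}\max_{1\le m\le j+4}\|[f]_m\| .
\end{equation}
These losses are harmless when $J<j<k-J$, because then $\binom kj^{-1/2}\le Ck^{-25}$.

We begin with $\tilde b$. Its components are sums of products $\partial X_0\,\partial z$ and $\partial_\xi z\,\partial z$. All derivatives of $\partial X_0$ are tame, and so are those of $\partial z$ up to order $J$. We use \eqref{mid} for the remaining terms and get
\[
\|\tilde b\|_k\le C\sum_{j\le k}2^{j-k}\|\nabla z\|_j+C_R(k+1)^{-6}\sZ_\infty^2 .
\]
Combining this with \eqref{shift}, \eqref{emb}, \eqref{small} and $\operatorname{div}\tilde b=0$, we obtain for $1\le j\le k$
\begin{equation}\label{btilde}
\sum_{m\ge0}\|\tilde b\|_m^2\le C\sZ^2,\qquad \|\tilde b\|_j\le C_Rk^3\sZ_\infty,\qquad
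\sup_\Omega\big(|\tilde b^3|_j+\phi|\tilde b|_j\big)\le C_Rk^{15}\sZ_\infty .
\end{equation}

Now write $b=b_0+\tilde b$ and sort the terms of $r_k$ and $\phi r_k''$ into three groups.

\emph{Group 1: the first factor is $\nabla^jb_0$ with $j\ge2$, or $\nabla^j\tilde b$ with $2\le j\le J$, and the second factor involves $v$ or $\varpi$.} The first factor is tame. With $m=k-j+1$, such a term of $r_k$ is bounded by
\[
C\tbinom kj^{-1/2}(C\sigma_k^{1/2}/R)^jR\,\gamma_m^{3/2}[v]_m\le
\begin{cases}CR^{-1}\gamma_m^{1/2}[v]_m,&j=2,\\ (C/R)^{j-1}[v]_m,&j\ge3.\end{cases}
\]
We used $\sigma_k\gamma_m\le m$, $\binom k2\ge m^2/2$, and $\binom kj\ge m^3/6$ for $j\ge3$. The terms of $\phi r''_k$ obey the same bound with $|\varpi|_m$ in place of $[v]_m$. For $r_k'$ the factor $\phi$ needed in \eqref{shift} is supplied by \eqref{b3}, so
\begin{equation}\label{r1}
|r_k'|_k\le CR^{-1}\gamma_k^{1/2}|\varpi|_{k-1}.
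\end{equation}

\emph{Group 2: the other terms whose second factor comes from $u_0$ or $\omega_0$, or has $k-j\le J$.} The first factor is $\nabla^j\tilde b$. The second factor, multiplied by $\phi$ in the case of $r_k''$, is tame by Lemma \ref{le:lin}. Such a term is bounded by $C2^{j-k}|\tilde b|_j$.

\emph{Group 3: the remaining terms.} They contain $\nabla^j\tilde b^l$ with $J<j<k-J$. In $r_k$ we put $\partial_\xi v$ in $L^\infty$ if $l=1,2$, and $\tilde b^3$ in $L^\infty$ if $l=3$. In $\phi r_k''$ we put $\phi\tilde b^l$ in $L^\infty$ if $l=1,2$, and $\tilde b^3$ in $L^\infty$ if $l=3$. By \eqref{shift}, \eqref{mid} and \eqref{btilde}, the sums over $j$ are at most $C_Rk^{-6}\sZ_\infty\sG$ and $C_Rk^{-6}\sZ_\infty\sP$. Only norms of $v$ and $\varpi$ of order at most $k$ occur.

Summing the three groups and taking $c_R$ small, we find
\begin{equation}\label{r2}
\sum_{k\le N}\|r_k\|_k^2\le C(\sG+\sZ)^2,\qquad \sum_{k\le N}\|\phi r_k''\|_k^2\le C(R^{-1}\sP+\sZ)^2 .
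\end{equation}

\subsection*{The energy estimate}
On $S$ we express $\partial_\eta$ through $Y$ and $\partial_\xi$. This gives
\begin{equation}\label{normal}
\|[v]_k\|\le C\|v\|_k+CR^{-1}\gamma_k^{-1}d_{k-1},
\end{equation}
and so $\sG\le C\sE+CR^{-1}\sD$. On the other hand \eqref{sys}, \eqref{crude} and \eqref{r2} give $\sD\le C(\sP+\sG+\sZ)$. Put $\sS=\sE+\sZ+R^{-1}\sP$ and $\mathcal C_0=0$. For large $R$ we conclude that
\begin{equation}\label{aux}
\sD\le C(\sP+\sS),\qquad \sG^2+\sum_{k\le N}\big(\|r_k\|_k^2+\|\mathcal C_k\|^2+\|\phi r_k''\|_k^2\big)\le C\sS^2 .
\end{equation}
Taking $B=A$ in \eqref{comm} shows that $\big|Y|v|_k\big|\le|\Lie\nabla^kv|_k+\mathcal C_k$. By \eqref{Hardy},
\begin{equation}\label{Hardy2}
\sum_{k\le N}\big\||v|_k/\phi\big\|^2\le C(\sP+\sS)^2 .
\end{equation}

Lemma \ref{le:lin} shows that $\langle\nabla^kv,\nabla^k\varpi\rangle_k$ is integrable and $O(\eta)$, and that its $Y$-derivative is integrable. That derivative therefore has integral zero. From \eqref{comm} and \eqref{sys} we get
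\[
\int\langle\nabla^kv,\Lie\nabla^k\varpi\rangle_k\le-\|\varpi\|_k^2+\|\varpi\|_k\big(\|r_k\|_k+\|\mathcal C_k\|\big).
\]
We pair the second equation of \eqref{sys} with $\nabla^kv$ and sum over $k\le N$. Using \eqref{damp}, \eqref{r1}, \eqref{aux} and \eqref{Hardy2}, we obtain
\[
\frac12\frac d{dt}\sum_{k\le N}\|v\|_k^2+\frac18\sE^2+\nu\sP^2\le\frac18\|v\|^2+C\nu(\sP+\sS)\sS+C\nu\sE .
\]
Now fix $R$ so large that $C(\sP+\sS)\sS\le\frac12\sP^2+C'(\sE^2+\sZ^2)$. For small $\nu$ it follows that
\begin{equation}\label{Ev}
\frac d{dt}\sum_{k\le N}\|v\|_k^2+c(\sE^2+\nu\sD^2)\le\|v\|^2+C\nu\sZ^2+C\nu^2 .
\end{equation}

It remains to estimate $z$. Let $\Lambda\ge32$ and $\lambda_k=(\Lambda+\gamma_k)/16$, so that $\Lambda+\gamma_k/8-\sigma_k^{-1}\ge\lambda_k$. By \eqref{damp} the seminorm $e^{-\Lambda t}\gamma_k[\,\cdot\,]_k$ decreases in time at rate at least $\lambda_k$. Moreover $\lambda_k$ increases with $t$. Since $\partial_tz(t)=v(t-h)$, the function $y_k=e^{-\Lambda t}\gamma_k[z]_k$ satisfies
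\[
\partial_ty_k^2+\lambda_ky_k^2\le\big(\lambda_k^{-1}e^{-2\Lambda t}\gamma_k^2[v]_k^2\big)\big|_{t-h}.
\]
Define $I(t)=\int_0^te^{-2\Lambda s}(\sE^2+\nu\sD^2)\,ds$, with $N=\infty$, and $I=0$ for $t\le0$. We integrate the last inequality, sum over $k$ and use \eqref{normal}. The result is
\begin{equation}\label{Ez}
\nu e^{-2\Lambda t}\sZ_\infty^2(t)+\nu\int_0^te^{-2\Lambda s}\sZ^2\,ds\le C(\nu R^2+\Lambda^{-1})\,I(t-h).
\end{equation}
If \eqref{small} holds on $[0,t]$, we multiply \eqref{Ev} by $e^{-2\Lambda t}$, integrate, and let $N\to\infty$. This yields
\begin{equation}\label{close}
e^{-2\Lambda t}\sum_k\|v(t)\|_k^2+I(t)\le C_1\nu^2+C_1(\nu R^2+\Lambda^{-1})\,I(t-h).
\end{equation}
Fix $\Lambda$, and then $\nu_0$, so that the last coefficient is at most $\frac12$.

Suppose that $I(t-h)\le2C_1\nu^2$. Then \eqref{Ez} gives $\sZ_\infty^2\le Ce^{4\Lambda T_0}\nu$ on $[0,t]$. This implies \eqref{small} after decreasing $\nu_0$, and \eqref{close} gives $I(t)\le2C_1\nu^2$. By induction over intervals of length $h$, this bound holds for all $t<T$. Hence $\|v\|_k\le Ce^{2\Lambda T_0}\nu$ for all $k$. The lower bound in \eqref{W1} turns this into \eqref{main}, and Proposition \ref{pr:key} is proved. \qed

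\section{Proof of Theorem \ref{th:profile}}

Extend $X$ smoothly past $t=T$ near $a_*$. We saw that $\mu(T,\cdot)$ has a non-degenerate minimum equal to zero, and there $\partial_t\mu<0$ and $f_{33}\ne0$. Thus (N2) and (N3) hold for $X$ at a point $(T,n_*,a_*)$. We use the coordinates of the Appendix based at this point, and choose the sign of $n_*$ so that $f_{33}>0$.

By the Morse lemma with parameters, $\sx_1=\tilde f+\theta^2$, where $\theta$ is a smooth coordinate replacing $s_3$. Completing the square in the Hessian of $\mu$, we find a coordinate $s=s_1-\lambda\sx_2$ and numbers $\ell_1,\ell_2>0$ such that
\[
\partial_s\tilde f=\mu=\tau+3\ell_1^{-2}s^2+\ell_2^{-2}\sx_2^2+O\big((\tau+|s|+|\sx_2|)(\tau+s^2+\sx_2^2)\big).
\]
Let $\Gamma(t,\sx_2)=\tilde f|_{s=0}$, and let $\mathcal B=\{|s|,|\sx_2|,|\theta|<r\}$ with $r$ small.

For $(t,x)$ near $(T,x_*)$, the fiber $\{X=x\}$ meets $\mathcal B$ in the single arc $\theta^2=\sx_1-\tilde f$, whose ends lie on $s=-r$. Before entering $\mathcal B$, the fiber stays in $\{\eta\le\eta_1\}\setminus\mathcal B$. There $|b|\ge c$ and $\nabla X$ is uniformly continuous up to time $T$. The relevant compact set is covered by finitely many cylinders in which the fibers are graphs of bounded slope. Hence $H=O(1)$ at the entry point.

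Take $x$ as in the theorem and write $s=-\ell_1\tau^{1/2}P$. On the arc, $\theta^2=\ell_1\tau^{3/2}Q^\tau(P)$, where
\[
Q^\tau\to Q_{\cX}\ \text{ locally uniformly in }(\cX,P),\qquad \partial_PQ^\tau=\mu/\tau\ge c(1+P^2).
\]
If $P^\tau$ denotes the root of $Q^\tau$, then $Q^\tau(P)\ge c(P-P^\tau)\big(1+(P-P^\tau)^2\big)$ for $P\ge P^\tau$.

Let $\mathcal J$ be the absolute value of the Jacobian of $a\mapsto(s,\sx_2,\theta)$. Then $|Ys|=2\mathcal J|\theta|$, so along the arc
\[
dH=\frac{|ds|}{2\mathcal J|\theta|}=\frac{\ell_1^{1/2}\tau^{-1/4}}{\mathcal J}\,\frac{|dP|}{2\sqrt{Q^\tau(P)}} .
\]
Put $\ell_3=\ell_1^{1/2}/\mathcal J(T,a_*)$. By dominated convergence, uniformly for bounded $\cX$ and $P$,
\begin{equation}\label{height}
\ell_3^{-1}\tau^{1/4}H\longrightarrow\frac{\cH(\cX)}2\mp\frac12\int_{P_0}^{\max(P,P_0)}\frac{dP'}{\sqrt{Q_{\cX}(P')}},
\end{equation}
with the minus sign on the first half of the arc. Since $H$ is monotone along the fiber, the particle located at height $\ell_3\tau^{-1/4}\cY$ satisfies $P\to\Theta(\cX,\cY)$, locally uniformly.

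The velocity $V$ is smooth in $(t,s,\sx_2,\theta)$, and $\theta=O(\tau^{3/4})$ for this particle. Hence
\[
V-u_*=s\,\partial_sV+\sx_2\,\partial_{\sx_2}V+O(\tau^{3/4}),
\]
with the derivatives taken at $(T,a_*)$. By the choice of $s_1$ we have $n_*\cdot\partial_sV=-1$. This proves \eqref{profile} with $\mathsf e=-\partial_sV$ and $\mathsf e'=\ell_2\partial_{\sx_2}V$.

For the particle $a_*$ we have $s,\sx_2,\theta=O(\tau)$, so $(\cX,P)\to0$. Thus \eqref{height} gives the first limit in \eqref{break}. Finally, on $\cY=\cH/2$ we have $\Theta=P_0(\cX)$ and $\partial_{\cY}\Theta=0$. Hence $\partial_{\cX_1}\Theta(0,\cH(0)/2)=-1$. The second part of \eqref{break} follows from \eqref{profile} and the mean value theorem. \qed

\section{Proof of Theorem \ref{th:generic}}

The matrix $\nabla_\xi u_0$ tends to zero at the wall and at infinity. So the part of $\cS$ with $t\le t_1$ lies in a compact set, locally uniformly in $u_0$. Convergence in $\mathcal G$ implies uniform convergence of all derivatives. Openness therefore follows from the implicit function theorem.

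For density we make four successive, arbitrarily small perturbations. They are compactly supported and of Gevrey class $5/4$, so the data stay in $\mathcal G$.

First we make $T_0$ finite. Take a unit vector $n$ with $n\cdot U=0$. The cross flow $n\cdot u_0$ vanishes at the wall and at infinity. After a perturbation it has a non-degenerate interior extremum. Near that point its gradient is a diffeomorphism onto a neighborhood of $0$, so it takes the value $-(n,0)/t_1$ for some large $t_1$. This says that $\Phi(t_1,n,a)=0$. Thus $T_0\le t_1$ for the new datum and for all nearby data. From now on we consider only $t\le t_1+1$.

Next choose a finite dimensional space $\mathcal V$ of scalar functions whose $2$-jets take all values at every point of the relevant compact set. We add elements of $\mathcal V\otimes\R^2$ to $u_0$. By Sard's theorem, $0$ is a regular value of $\Phi$ for almost every perturbation. A failure of (N3) at a point of $\cS$ means either that $\nabla X_0=0$, or that $\Phi=0$ and a quadratic form vanishes on a plane. Each alternative imposes six independent conditions on the $2$-jet, while $(t,n,a)$ has five dimensions. So for almost every perturbation (N3) holds on all of $\cS$. Both properties persist under small perturbations.

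Third, we make $t|_{\cS}$ a Morse function. In the coordinates of the Appendix, its critical points are the solutions of $\mu=0$, $\nabla'\mu=0$. At such a point $(t_0,n_0,a_0)$, vary $u_0$ in the direction $n_0\varphi$, where $\varphi\in\mathcal V$ has the $2$-jet $s_1(c_1s_1+c_2s_2)$. The first variation of $\tilde f$ is $t\varphi|_{s_3=\psi}$. So the variation of $(\mu,\nabla'\mu)$ at the point is $(0,2t_0c_1,t_0c_2)$. Since $\partial_t\mu=-1$, the map $(\mu,\nabla'\mu)$ is a submersion in the variables and parameters together. By Sard's theorem, for almost every small perturbation $\nabla'^2\mu$ is invertible at all critical points.

Now $t|_{\cS}$ has finitely many pairs of minimizers. They are non-degenerate, and by (N3) they lie over distinct points $a$. Select one of them and add $-\varepsilon n_0\varphi$ to $u_0$, where $\varphi=s_1$ near the selected point and $\varphi=0$ near the others. This lowers $\mu$ by $\varepsilon t$ near the selected point. For small $\varepsilon>0$ the minimum is attained only there, and (N1)--(N3) hold. \qed

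\section{Final remarks}

Two exponents decide the proof. The metric $G$ degenerates like $T-t$, while the loss of derivatives lets the Gevrey radius shrink like $(T-t)^{3/2}$. The gap between them produces the damping \eqref{damp}. For data which violate (N2) or (N3) we have no such control of the rate.

Our theorems concern a constant outer flow and a viscosity which is small in terms of the datum. They do not show that $X$ stays smooth up to the first zero of $b$ for every solution and every $\nu$. They also make no claim about the Navier--Stokes equations near the separation time.

\section{Appendix}

We first set up coordinates near a point where the rank drops. Let $X$ be smooth near $(t_0,a_0)$ and let $\Phi=\nabla(n\cdot X)$ vanish at $(t_0,n_0,a_0)$. Assume that at this point $D\Phi$ is onto, $t|_{\cS}$ is critical, and (N3) holds. Let $\sx_1,\sx_2$ be the components along $n_0,n_0^\perp$ of
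\[
X-X(t_0,a_0)-(t-t_0)\,\partial_tX(t_0,a_0).
\]
The Lagrange multiplier rule gives a vector $e$ with $e\cdot D\Phi=-dt$. At the base point this means
\[
\partial_e\partial_t\sx_1=-1,\qquad \partial_e\sx_2=0,\qquad \partial_e\nabla\sx_1=0 .
\]
Choose affine coordinates $(s_1,s_2,s_3)$ centered at $a_0$ such that $ds_1=-d_a\partial_t\sx_1$, $ds_2=d_a\sx_2$ and $\partial_{s_1}=e$ at the base point. We may replace $s_2$ by $\sx_2$ and write $\sx_1=f(t,s_1,\sx_2,s_3)$. At the base point,
\begin{equation}\label{f}
Df=0,\qquad f_{1t}=-1,\qquad f_{11}=f_{12}=f_{13}=0,\qquad f_{33}\ne0 .
\end{equation}
The equation $f_3=0$ defines $s_3=\psi(t,s_1,\sx_2)$. Put $\tilde f=f|_{s_3=\psi}$, $\mu=\partial_{s_1}\tilde f=f_1|_{s_3=\psi}$ and $\nabla'=(\partial_{s_1},\partial_{\sx_2})$. At the base point,
\begin{equation}\label{mu}
\mu=0,\qquad \partial_t\mu=-1,\qquad \nabla'\mu=0 .
\end{equation}
The field $b$ vanishes exactly where $f_1=f_3=0$. So $\cS$ is parametrized by $\{\mu=0\}$, and the Hessian of $t|_{\cS}$ is $\nabla'^2\mu$.

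\begin{lemma}\label{le:geo}
Let $u_0$ be non-degenerate. There are positive constants $\delta,\eta_0,\eta_1,\kappa,c,K$, with $\eta_0\le\frac12$, and a smooth time independent metric $G_\circ$, with the following properties. The metric $G_\circ$ equals $|d\xi|^2+\phi^{-2}d\eta^2$ outside a compact subset of $\{2\eta_0<\eta<\eta_1\}$. If $X$ is admissible on $[0,T]$, then $T\le T_0+C\delta$, $|b|\ge c\tau$, and $|\nabla_\xi X-I|\le\frac14$ for $\eta\notin(2\eta_0,\eta_1)$. Moreover, let $*$ be the Hodge star of $G_\circ$ and put
\begin{equation}\label{Gdef}
\begin{gathered}
\beta=\chi\,\frac{d\eta}\eta+(1-\chi)*(dX^1\wedge dX^2),\\
\widetilde G=(n_0\cdot dX)^2+\kappa^2(n_0^\perp\cdot dX)^2+\beta^2,\qquad G=\Big(\frac{21}{20}+\frac\tau c\Big)^2\widetilde G .
\end{gathered}
\end{equation}
Then every tangent vector $\zeta$ satisfies
\begin{gather}
\max(\tau,c|b|)\,|\zeta|_{G_\circ}\le|\zeta|_G\le K|\zeta|_{G_\circ},\label{G1}\\
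-\partial_t|\zeta|_G\le\tfrac{11}{10}|\zeta|_{G_\circ}+K|\zeta|_G .\label{G2}
\end{gather}
\end{lemma}

\begin{proof}
The statement on $\nabla_\xi X$ holds for small $\eta_0,\delta$ and large $\eta_1$. Take the coordinates above for $X_0$ at $(T_0,n_0,a_0)$, and let $G_\circ=|ds|^2$ near $a_0$. For an admissible $X$ we define $\sx_i,f,\psi,\mu$ with the same $s$, the same $n_0$ and the same subtracted affine function. They change by $O(\delta)$, together with the derivatives used below.

Let $\mathcal Q$ be the box $|t-T_0|,|s_1|,|\sx_2|\le r$, $|s_3|\le C_0r$, where $C_0$ is chosen so that it contains the graph of $\psi$. We take $\kappa$, then $r$, then $\delta$ small. Below, $o(1)$ denotes quantities which are small with $r$ and $\delta$.

By \eqref{mu}, $\mu>0$ at $t=T_0-r$ and $\partial_t\mu=-1+o(1)$ in $\mathcal Q$. The function $\mu$ cannot vanish before time $T$. Evaluating at $s_1=\sx_2=0$ gives $T\le T_0+C\delta$. Integrating backward from $T$ gives $\mu\ge(1-o(1))\tau$. By \eqref{f} we have $f_1\ge\mu-o(1)|f_3|$, and therefore
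\[
|(f_1,f_3)|\ge(1-o(1))\,\tau\quad\text{in }\mathcal Q .
\]

Put $p=\nabla_s\sx_1$ and $q=\nabla_s\sx_2$. In $\mathcal Q$,
\[
|\zeta|_{\widetilde G}^2=(p\cdot\zeta)^2+\kappa^2(q\cdot\zeta)^2+((p\times q)\cdot\zeta)^2 .
\]
Up to $o(1)$ we have $p=0$, $q=e_2$, $\partial_tp=-e_1$ and $\partial_t(p\times q)=-e_3$. For small $\kappa$ this gives $\big|\partial_t|\zeta|_{\widetilde G}\big|\le1.01|\zeta|_{G_\circ}$.

Write $p=p'+o(1)q$ with $p'\perp q$. Since $p=f_1e_1+f_2q+f_3e_3$, we have $|p'|\ge(1-o(1))\tau$. The vectors $p'$, $q$ and $p\times q$ are orthogonal, so $|\zeta|_{\widetilde G}\ge(1-o(1))|p'||\zeta|_{G_\circ}$. As $|b|$ is comparable to $|p'|$, we obtain $|b|\ge c\tau$ and \eqref{G1} in $\mathcal Q$. We also obtain \eqref{G2}, because $1.01\cdot\frac{21}{20}<\frac{11}{10}$ and $\tau|\zeta|_{G_\circ}\le|\zeta|_G$.

Outside the box of half the size, (N1) and compactness bound $|b|$ from below when $\delta$ is small. There the three forms defining $\widetilde G$ are bounded for $g_\circ$, and $dX^1\wedge dX^2\wedge\beta=\beta(b)\,da$ with $\phi\beta(b)$ bounded from below. Hence $|\zeta|_{\widetilde G}\ge c|\zeta|_{G_\circ}$ for small $c$, while $\big|\partial_t|\zeta|_{\widetilde G}\big|\le C|\zeta|_{G_\circ}$. This gives \eqref{G1} and \eqref{G2} for large $K$.
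\end{proof}

\begin{lemma}\label{le:int}
Let $\nu\le1$. If $\|v\|_{H^2}\le C_0$ and $\|Z^\alpha v\|\le C_0\nu^{1/2}$ for $|\alpha|\le8j+18$, then $|Z^\alpha\nabla v|\le C_jC_0\,\nu^{1/16}$ for $|\alpha|\le j$.
\end{lemma}

\begin{proof}
We may assume $C_0=1$. For $\eta\ge\frac12$ use the Sobolev embedding. On a layer $r\le\eta\le2r\le1$ use the variables $(\xi,\log\eta)$. In these variables $\partial_\eta^2v=\eta^{-2}(Z_3^2-Z_3)v$ is $O(r^{-1/2})$ in $L^2$ and $O(\nu^{1/2}r^{-5/2})$ in $H^{8(j+2)}$. Interpolation with weights $\frac78$ and $\frac18$, followed by the embedding $H^{j+2}\subset C^j$, gives
\[
|Z^\alpha\partial_\eta^2v|\le C\nu^{1/16}\eta^{-3/4}\qquad\text{for }|\alpha|\le j .
\]
Integrating in $\eta$ bounds $\partial_\xi^\alpha\partial_\eta v$ and $\partial_\xi^\alpha\partial_\xi v$; for the latter one uses the Sobolev embedding in $\xi$ and $\|\partial_\xi^{\alpha'}\partial_\eta v\|^2\le\|\partial_\xi^{2\alpha'}v\|\,\|v\|_{H^2}$ up to a constant. The derivatives which contain $Z_3$ are bounded by means of $Z_3\partial_\eta v=\eta\,\partial_\eta^2v$ and $Z_3\partial_\xi v=\eta\,\partial_\xi\partial_\eta v$. The displayed bound also shows that $\nabla v$ is H\"older continuous up to the wall when $j\ge1$.
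\end{proof}

\begin{lemma}\label{le:lin}
Let $X$ be admissible and $\nu\le1$. Then \eqref{lin} has a unique solution $V=u_0+v$ with $v\in L^\infty_tH^2$, and
\begin{equation}\label{H2}
\|v\|_{H^2}+\nu^{-1}\|\partial_tv\|\le C,\qquad |Z^\alpha\nabla v|\le C\quad\text{for }|\alpha|\le J+1,
\end{equation}
where $C$ is independent of $X$ and $\nu$. Moreover, every $Z^\alpha v$ and $Z^\alpha\nabla v$ belongs to $L_t^\infty(L^2\cap L^\infty)$.
\end{lemma}

\begin{proof}
For $0<\varepsilon\le\nu$ replace $\nu Y^2$ by $\partial_i(m^{il}\partial_l\,\cdot\,)$, where $m^{il}=\nu b^ib^l+\varepsilon\delta^{il}$. This is a uniformly parabolic Dirichlet problem. Its coefficients are Lipschitz in time and have bounded conormal derivatives of all orders. Also $\partial_tv(0)=(\nu\partial_\eta^2+\varepsilon\Delta)u_0\in L^2$. Difference quotients in $t$ and along the flows of the $Z_i$ show that $\partial_tv$ and all $Z^\alpha v$ lie in $C_tL^2\cap L^2_tH^1_0$. We derive bounds which are uniform in $\varepsilon$.

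Let $|\alpha|=k$. In the energy identity for $Z^\alpha v$, the commutator terms have the forms
\[
\nu\int\rho\,\partial_lZ^{\alpha'}v\,\partial_iZ^\alpha v,\qquad \nu\int\rho\,\partial_lZ^{\alpha'}v\,Z^\alpha v,\qquad |\alpha'|<k,
\]
where $\rho$ has bounded conormal derivatives. There are similar terms with $\varepsilon$ in place of $\nu$, for which the $\varepsilon$-dissipation suffices. When $|\alpha'|=k-1$, only one $Z$ has fallen on $b\otimes b$, so one of the two derivatives in the first form is $Y$.

Every $\partial_i$ is a combination of $Y$ and the $Z_l$ with coefficients of the same type as $\rho$. We decompose $\partial_iZ^\alpha v$ in this way and integrate the $Z$ part by parts. The source terms coming from $u_0$ are treated likewise. With $e_k=\sum_{|\alpha|=k}\|Z^\alpha v\|^2$ and $e_k'=\sum_{|\alpha|=k}\|YZ^\alpha v\|^2$, we get
\[
\frac d{dt}e_k+\nu e'_k\le C_k\nu\Big(1+\sum_{j\le k}e_j+\sum_{j<k}e_j'\Big).
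\]
Hence $e_k\le C_k\nu$ by induction. The constant $C_k$ involves at most $k+1$ conormal derivatives of $b$. By \eqref{adm} it is independent of $X$ when $k<M$.

On $S$ the equation and \eqref{b3} give
\[
|\partial_\eta^2V|\le C\big(\nu^{-1}|\partial_tv|+|\nabla\partial_\xi V|+|\nabla V|+|\partial_\xi V|/\eta\big).
\]
We use the classical Hardy inequality and $\|\nabla\partial_\xi v\|^2\le C\|\partial_\xi^2v\|\|v\|_{H^2}$ to conclude that
\[
\|v\|_{H^2}\le C(1+\nu^{-1}\|\partial_tv\|).
\]
In the same way $\|\partial_i(\partial_tm^{il}\,\partial_lV)\|\le C\nu(1+\|v\|_{H^2})$. The equation for $\partial_tv$ then yields $\frac d{dt}\|\partial_tv\|\le C(\nu+\|\partial_tv\|)$. This proves the first bound in \eqref{H2}.

The remaining assertions follow from Lemma \ref{le:int}. We then let $\varepsilon\to0$. Uniqueness follows from the $L^2$ energy identity.
\end{proof}

\end{document}
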